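\documentclass[11pt,a4paper,leqno]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=3cm]{geometry}
\usepackage[center]{titlesec}
\titleformat{\section}{\centering\normalsize\scshape}{\thesection.}{0.5em}{}
\titleformat{\subsection}{\normalsize\bfseries}{\thesubsection.}{0.5em}{}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\Proof}{\noindent\textbf{Proof}\hspace{0.3cm}}
\newcommand{\End}{\hfill$\Box$\medskip}

\begin{document}

\begin{center}
\textbf{\large DESTRUCTION AND PERSISTENCE OF LAGRANGIAN TORUS\\ AT THE CRITICAL REGULARITY}
\end{center}
\begin{center}
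Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{quote}
\small {\sc Abstract.} Let $H_0(y)$ be a positive definite integrable Hamiltonian with $d\geq2$ degrees of freedom. We prove that its Lagrangian torus with rotation vector $\omega$ can be destroyed by arbitrarily $C^{2d}$-small perturbations if and only if $\omega$ is not of constant type. Every torus can be destroyed in the Zygmund class of order $2d$. In the Besov class $B^{2d}_{\infty,q}$, a torus of constant type can be destroyed if and only if $q>2$.
\end{quote}

\section{Introduction and main results}

Herman \cite{H1} showed that an invariant circle of an integrable twist map, with any prescribed rotation number, can be destroyed by $C^{3-\delta}$-small perturbations. For $H_0=\frac12|y|^2$ with $d$ degrees of freedom, Cheng \cite{C} destroyed the KAM torus with a given rotation vector in the $C^{2d-\delta}$ topology. Cheng and Wang \cite{CW} then excluded every Lagrangian torus with that rotation vector, in the same topology. Wang \cite{W} obtained this with trigonometric polynomials, and in finer topologies when the rotation vector has a larger Diophantine exponent.

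In the opposite direction, recall that $\omega\in\R^d$ is Diophantine with exponent $\tau\geq d-1$ if, for some $\gamma>0$,
\begin{equation}\label{dio}
|k\cdot\omega|\geq\gamma|k|^{-\tau}\qquad\text{for all }k\in\Z^d\setminus\{0\},
\end{equation}
and is of \emph{constant type} if one can take $\tau=d-1$. Tori of constant type persist under $C^{2d+\delta}$-small perturbations (\cite{P1}, see also \cite{S}). Albrecht \cite{A} and Paulusch \cite{Pa1,Pa2} replaced the H\"older condition on the derivatives of order $2d$ by a Dini condition. For twist maps, which correspond to $d=2$, Herman \cite{H2} reached the critical class $C^3$.

This leaves the class $C^{2d}$ itself. Whether it suffices for persistence is recorded as an open question in \cite{W,Pa1}. We answer it for every $d$ and every $\omega$. We call $H_0\in C^\infty(\R^d)$ \emph{positive definite} if it is superlinear and its Hessian is positive definite everywhere.

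\begin{Theorem}\label{main}
Let $H_0$ be positive definite, $d\geq2$ and $\omega\in\R^d$.
\begin{itemize}
\item If $\omega$ is not of constant type, there are $V_n\in C^\infty(\T^d)$ with $\|V_n\|_{C^{2d}}\to0$ such that $H_0(y)+V_n(x)$ has no Lagrangian torus with rotation vector $\omega$.
\item If $\omega$ is of constant type, then $H_0(y)+P(x,y)$ has a Lagrangian torus with rotation vector $\omega$ whenever $\|P\|_{C^{2d}}$ is small enough.
\end{itemize}
\end{Theorem}

Both halves follow from finer statements. Let $\T^d=\R^d/2\pi\Z^d$. Fix a smooth radial function $\vartheta$ with $\vartheta(\xi)=1$ for $|\xi|\leq\frac12$ and $\vartheta(\xi)=0$ for $|\xi|\geq1$. Let $S_N$ be the Fourier multiplier $\vartheta(\xi/N)$, acting in all the variables. The Besov norms are
\[
\|f\|_{B^r_{\infty,q}}=\|S_1f\|_\infty+\big\|\big(2^{jr}\|(S_{2^j}-S_{2^{j-1}})f\|_\infty\big)_{j\geq1}\big\|_{\ell^q}.
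\]
One has $B^{2d}_{\infty,1}\subset C^{2d}\subset C^{2d-1,1}\subset B^{2d}_{\infty,\infty}\subset C^{2d-\delta}$, where $B^{2d}_{\infty,\infty}$ is the Zygmund class. We write $C^{2d-1,\varpi}$ for the functions whose derivatives of order $2d-1$ have a multiple of the nondecreasing function $\varpi$ as modulus of continuity.

\begin{Theorem}\label{destr}
Let $H_0$ be positive definite, $d\geq 2$ and $\omega\in\R^d$. Each of the following is achieved by a sequence $V_n\in C^\infty(\T^d)$ such that $H_0+V_n$ has no Lagrangian torus with rotation vector $\omega$:
\begin{enumerate}
\item[(1)] $V_n$ is bounded in $C^{2d}$, and $V_n\to0$ in $C^{2d-1,\varpi}$ for every $\varpi$ with $\varpi(t)/t\to\infty$ as $t\to0$;
\item[(2)] $V_n\to0$ in $B^{2d}_{\infty,q}$, for any given $2<q\leq\infty$;
\item[(3)] $V_n\to0$ in $B^{2d}_{\infty,1}$, provided $\omega$ is not of constant type.
\end{enumerate}
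\end{Theorem}

\begin{Theorem}\label{pers}
Let $d\geq2$, let $\omega$ satisfy \eqref{dio} and put $r=2\tau+2$. Let $H_0$ be $C^\infty$ near $y_0$, with $\nabla H_0(y_0)=\omega$ and $D^2H_0(y_0)$ invertible. There is $\eps>0$ with the following property. Let $P$ be a function on $\T^d\times\R^d$ such that
\begin{enumerate}
\item[(i)] $r$ is an integer and $\|P\|_{C^{r-1,1}}\leq\eps$, or
\item[(ii)] $\|P\|_{B^r_{\infty,2}}\leq\eps$, or
\item[(iii)] $P=P(x)$ and $\|P\|_{W^{r,2}(\T^d)}\leq\eps$.
\end{enumerate}
Then there are a closed one-form $p$, of class $C^s$ for all $s<\tau+1$, and a homeomorphism $h$ of $\T^d$ homotopic to the identity, with $h^{\pm1}\in W^{1,q}$ for all $q<\infty$, such that
\[
t\mapsto\big(h(\theta+t\omega),\,p(h(\theta+t\omega))\big)
\]
is an orbit of $H_0+P$ for every $\theta$. If moreover $P\in C^{r'}$ for some $r'>r$, with finite but arbitrarily large norm, then $h$ is a $C^1$ diffeomorphism.
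\end{Theorem}

Theorem \ref{main} follows from Theorem \ref{destr}(3) and Theorem \ref{pers}(i). Taking $\tau=d-1$ in Theorem \ref{pers} also shows that nothing in Theorem \ref{destr} can be improved: one cannot take $\varpi(t)=t$ in (1) or $q=2$ in (2), nor drop the condition on $\omega$ in (3). For $\tau>d-1$ we do not claim a converse to Theorem \ref{pers}.

As in \cite{CW,W}, we work with graphs.

\begin{Definition}
A Lagrangian torus with rotation vector $\omega$ is an invariant graph $\{y=p(x)\}$ of a closed Lipschitz one-form $p$ on $\T^d$, on which every orbit has rotation vector $\omega$. If at least one orbit on such a graph has rotation vector $\omega$, we call it an $\omega$-graph.
\end{Definition}

Our examples have no $\omega$-graph at all.

The results rest on one mechanism. A perturbation of size $a_j$ in $C^{2d}$ at the $j$-th scale multiplies the derivative of the conjugacy by a factor $\Id+O(a_j)$ whose oscillation has mean zero. The moments of the product are governed by $\sum a_j^2$, and not by $\sum a_j$. For a bounded derivative of order $2d$ the sum of squares is finite by orthogonality, and the torus persists. When the sum is large, the product behaves like a Riesz product, and the torus becomes so distorted that a small bump destroys it.

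Several ingredients are borrowed. The two-stage perturbation, a pendulum followed by a bump, comes from \cite{Be,CW}. Obstructions from the Riccati equation go back to Green, Mather and Herman \cite{G,Ma,H3}. Iteration with smoothing is due to Moser \cite{Mo}. The use of integral norms for the small divisors follows R\"ussmann \cite{R} and P\"oschel \cite{P2}. The latter linearizes vector fields on the torus under an $\ell^1$ condition on the $L^2$ norms of the dyadic blocks; see \cite{LW} for the related endpoint for circle maps. Conjugacies with merely integrable derivative appear in dimension one in \cite{H2}. Lemma \ref{square} is a square function estimate in the spirit of \cite{D}.

Section 2 treats resonant vectors. Section 3 treats non-resonant ones and completes the proof of Theorem \ref{destr}. Section 4, which is independent of the other two, proves Theorem \ref{pers}. We write $\av f$ or $\bar f$ for the mean value of $f$, and $\partial_\omega=\omega\cdot\nabla$. For a symmetric matrix $Q$ we put $Q(u,u')=u\cdot Qu'$. The norm $|A|$ of a matrix is the Hilbert--Schmidt norm. The point $y_0$ satisfies $\nabla H_0(y_0)=\omega$, and $B=D^2H_0(y_0)$.

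\section{Destruction of Lagrangian torus with a resonant rotation vector}

In this section and the next, $H_0$ is positive definite.

\begin{Lemma}\label{res}
If $k\cdot\omega=0$ for some $k\in\Z^d\setminus\{0\}$, there are potentials $V$, arbitrarily small in the $C^\infty$ topology, such that $H_0+V$ has no $\omega$-graph.
\end{Lemma}

We first prove an inequality which is also needed in Section 3.

\subsection{An a priori inequality}

Let $H=H_0(y)+V(x)$ be smooth. A \emph{smooth KAM torus} of $H$ is a pair $(h,p)$, where $p$ is a smooth closed one-form with $H(x,p(x))$ constant, and $h$ is a smooth diffeomorphism homotopic to the identity with $\partial_\omega h=\nabla H_0(p\circ h)$. For $H=H_0$ we always take the flat torus $(\id,y_0)$. Put $A=Dh$. The change of coordinates
\[
x=h(\theta),\qquad y=p(h(\theta))+A(\theta)^{-T}I
\]
is symplectic and preserves $\omega$-graphs. Up to a constant, it turns $H$ into
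\begin{equation}\label{K}
K(\theta,I)=\omega\cdot I+\tfrac12Q(\theta)(I,I)+O(|I|^3),\qquad Q=A^{-1}D^2H_0(p\circ h)A^{-T}.
\end{equation}
The function $\ell=K-\omega\cdot I$ is convex in $I$, and it is bounded below by a positive multiple of $\min(|I|,|I|^2)$.

\begin{Lemma}\label{apriori}
Let $U(\theta)\geq0$ be smooth, and let $I(\theta)=c+\nabla u(\theta)$ be an $\omega$-graph of $K-U$. Then $K(\theta,I(\theta))=E+U(\theta)$ for a constant $E$, and
\[
\ell(\theta,I(\theta))\leq U(\theta)-\partial_\omega u(\theta).
\]
\end{Lemma}

\Proof Almost everywhere $DI$ exists and is symmetric. Invariance then says that the gradient of $K(\theta,I(\theta))-U(\theta)$ vanishes, which gives $E$. Along an orbit on the graph, convexity yields $\dot\theta\cdot I=K_I\cdot I\geq K\geq E$. On an orbit with rotation vector $\omega$, the time average of $\dot\theta\cdot I$ is $c\cdot\omega$. Hence $E\leq c\cdot\omega$, and $\ell=E+U-c\cdot\omega-\partial_\omega u\leq U-\partial_\omega u$.\End

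\subsection{Proof of Lemma \ref{res}}

Here $K(I)=H_0(y_0+I)-H_0(y_0)$. Take $k$ indivisible, and put $\phi=k\cdot x$ and $\Sigma=\{\phi\in2\pi\Z\}$. Cutting $\T^d$ along $\Sigma$ gives the cylinder $\{0\leq\phi\leq2\pi\}$, with two boundary components.

Fix a small $\eta>0$. The strictly convex function $\lambda\mapsto K(\lambda k)$ has its minimum $0$ at $\lambda=0$. So the equation $K(\lambda k)=\eta(1-\cos\phi)$ has two solutions $\lambda_-(\phi)\leq0\leq\lambda_+(\phi)$. Put $f_\pm=\int_0^\phi\lambda_\pm$. The orbits of the vector field $\nabla K(\nabla f_\pm)$ cross the open cylinder, with $\pm\dot\phi>0$. Fix one orbit $\gamma_\pm$ for each sign. Since $d\geq2$, the closed set $\Sigma\cup\gamma_+\cup\gamma_-$ is not all of $\T^d$. Choose $U_1\geq0$, not identically zero, supported outside this set and as small as we like in $C^\infty$. Put $U=\eta(1-\cos\phi)+U_1$.

Suppose that $K-U$ has an $\omega$-graph $I$. Since $\omega$ is tangent to $\Sigma$, integrating the inequality of Lemma \ref{apriori} over $\Sigma$ gives $I=0$ on $\Sigma$. Hence $E=0$ and $\Sigma$ is invariant. On the cylinder $I=\nabla f$, where $f=0$ on $\{\phi=0\}$ and $f$ equals a constant $a$ on $\{\phi=2\pi\}$.

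Let $\gamma$ be the orbit on the graph through a point where $U_1>0$. Along it, $\frac{d}{dt}f\geq K=U>0$. As $f$ is bounded, $\int U(\gamma)\,dt<\infty$, so $\gamma$ tends to the boundary as $t\to\pm\infty$. Since $f$ increases, $\gamma$ goes from one boundary component to the other. Exchanging $k$ and $-k$ if necessary, we may assume that $\phi$ goes from $0$ to $2\pi$. By convexity,
\[
\tfrac{d}{dt}(f-f_+)(\gamma)\geq U_1(\gamma),\qquad \tfrac{d}{dt}(f_+-f)(\gamma_+)\geq-U_1(\gamma_+)=0 .
\]
The first inequality gives $a>f_+(2\pi)$ and the second gives $a\leq f_+(2\pi)$. This contradiction proves the lemma, with $V=-U$.\End

\section{Destruction of Lagrangian torus with a non-resonant rotation vector}

Let $\omega$ be non-resonant, and put $\|k\|=B(k,k)^{1/2}$. Set $\nu_0=\infty$. Among the nonzero integer vectors with $|k\cdot\omega|<\nu_{n-1}$, consider those of least norm, and let $k_n$ be one of these with least $|k\cdot\omega|$. Choose its sign so that $\nu_n=k_n\cdot\omega>0$, and put $N_n=\|k_n\|$. Then $N_n$ is nondecreasing and tends to infinity, and $k_{n-1},k_n$ are linearly independent. Minkowski's theorem gives
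\begin{equation}\label{mink}
\nu_n<\nu_{n-1}\leq CN_n^{1-d}\qquad(n\geq2).
\end{equation}
If $N_n\leq\|k\|<N_{n+1}$, then $|k\cdot\omega|\geq\nu_n$. So $\liminf\nu_nN_n^{d-1}=0$ when $\omega$ is not of constant type.

Since $|(k_n-k_{n-1})\cdot\omega|<\nu_{n-1}$, we have $\|k_n-k_{n-1}\|\geq N_n$, and hence $2B(k_n,k_{n-1})\leq N_n^2$. Therefore the vector
\[
m_n=k_n-\varsigma_nk_{n-1},\qquad\varsigma_n=\nu_n/\nu_{n-1}\in(0,1),
\]
satisfies $m_n\cdot\omega=0$ and $B(m_n,k_n)\geq N_n^2/2$. From now on $n$ runs through a subsequence along which $\varsigma_n$ converges and
\begin{equation}\label{dirs}
\frac{k_n}{N_n}\to e,\quad\frac{k_{n-1}}{N_n}\to e',\quad\frac{m_n}{N_n}\to m,\qquad\text{so that}\quad\|e\|=1,\quad B(m,e)\geq\tfrac12 .
\end{equation}
If $\omega$ is not of constant type, we also require $\nu_nN_n^{d-1}\to0$ along the subsequence.

For a smooth KAM torus, with the notation of \eqref{K}, we define
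\[
\chi=(1+|A^{-1}|^2)^{-d-1},\qquad\mathcal D=\bar\chi\,\bar Q(e,e),\qquad\Pi\xi=\frac{e\cdot\xi}{\bar Q(e,e)}\,\bar Qe .
\]
The number $\mathcal D$ measures the distortion of the torus, and $\Pi$ is a projection. The first of the following lemmas says that a distorted torus is easy to destroy. The second will be used to create distortion.

\begin{Lemma}\label{bump}
Let $H=H_0+V$ have a smooth KAM torus with $\bar Q(m,m)\geq c_0|\bar Q|$. For large $n$ there is $V_n\in C^\infty(\T^d)$ such that $H+V_n$ has no $\omega$-graph and
\[
\|V_n\|_{C^l}\leq C\mathcal D^{-1}N_n^{l-2d}\qquad(0\leq l\leq2d+1).
\]
Here $C$ depends only on $H_0$, $\omega$ and $c_0>0$.
\end{Lemma}

\begin{Lemma}\label{distort}
Let $H=H_0+V$ have a smooth KAM torus $(h,p)$, and let $0<a<1$. Assume that $\omega$ is of constant type or that $H=H_0$. For large $n$ there is $V_n\in C^\infty(\T^d)$ such that $H+V_n$ has a smooth KAM torus $(h_n,p_n)$ with, uniformly as $n\to\infty$,
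\[
p_n\circ h_n=p\circ h+o(1),\qquad Dh_n=A\,\big(\Id+a\cos(k_n\cdot\theta)\,\Pi\big)+o(1),
\]
and
\[
\|V_n\|_{C^l}\leq C_a\mathcal D^{-1}\nu_n^2N_n^{l-2}\qquad(0\leq l\leq2d+1).
\]
Here $C_a$ depends only on $H_0$ and $a$, and $C_a\leq Ca$ for $a\leq\frac12$.
\end{Lemma}

In this section, constants called $C$ or $c$ do not depend on the torus. Those implied by $O(\cdot)$ and $o(\cdot)$ may depend on everything except $n$.

\subsection{Proof of Lemma \ref{bump}}

Write $N=N_n$, $\nu=\nu_{n-1}$ and $g=|\bar Q|$. Fix a smooth $f\geq0$ supported in $[-1,1]$, with $f(z)=1-z^2$ for $|z|\leq\frac12$. Let $\delta>0$ be small, depending only on $H_0$ and $c_0$. Put
\[
\rho=\delta^2,\qquad w(s,z)=f(s/\rho)f(z/\rho).
\]
Define $w_n$ on $\T^2$ by $w_n(\phi_1,\phi_2)=w(\phi_1,\phi_2-\varsigma_n\phi_1)$ for $|\phi_1|,|\phi_2|\leq\pi$, and set
\[
U(\theta)=\frac{\delta\nu^2}{N^2\bar\chi g}\,\chi(\theta)\,w_n(k_{n-1}\cdot\theta,k_n\cdot\theta),\qquad V_n=-U\circ h^{-1}.
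\]
In a derivative of $V_n$ of order $l$, the terms of order $N^l$ are those in which every derivative falls on $w_n$ and produces a factor $A^{-1}$. Since $\chi|A^{-1}|^l\leq1$ and $g\geq c\,\bar Q(e,e)$, the bound on $V_n$ follows from \eqref{mink}.

Every continuous function $F$ on $\T^d$ is a uniform limit of functions $\bar F+\partial_\omega R$, with $R$ a trigonometric polynomial. This gives two averaging facts.
\begin{itemize}
\item[(a)] If $f_n$ is bounded in $L^1$ and $\partial_\omega f_n\to0$ in $L^1$, then $\av{(F-\bar F)f_n}\to0$.
\item[(b)] If $\dot\theta_n\to\omega$ uniformly, then $F(\theta_n(t/\nu))\to\bar F$ weakly-$*$ in $L^\infty[-1,1]$.
\end{itemize}
The map $\theta\mapsto(k_{n-1}\cdot\theta,k_n\cdot\theta)$ preserves the normalized Lebesgue measure. Suppose that $K-U$ has an $\omega$-graph $I=I_n$ for infinitely many $n$. Lemma \ref{apriori} and (a) give, for large $n$,
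\begin{equation}\label{L2}
\av{\ell(\cdot,I)}\leq\av U\leq C\delta\rho^2\nu^2/(gN^2).
\end{equation}

\medskip\noindent\textbf{Claim 1.} $\|I\|_\infty=o(\nu)$ and $\|DI\|_\infty=O(\nu)$.

\Proof By \eqref{L2}, $I=o(1)$ at some point. So $E=o(1)$, and $\mu=\|I\|_\infty$ is bounded by superlinearity. Thus $\|I\|_{L^2}=O(\nu/N)$.

The flow on the graph is bi-Lipschitz, so the set where $I$ is differentiable is invariant. Along almost every orbit, $Y(t)=DI(\theta(t))$ is a symmetric solution on all of $\R$ of
\begin{equation}\label{ric}
\dot Y=-YK_{II}Y-YK_{I\theta}-K_{\theta I}Y-K_{\theta\theta}+D^2U .
\end{equation}
Here $K_{\theta I}=O(\mu)$, $K_{\theta\theta}=O(\mu^2)$, $D^2U=O(\nu^2)$, and $K_{II}\geq2\kappa\,\Id$ for some $\kappa>0$ independent of $n$. For a unit vector $\xi$, the function $y=Y(\xi,\xi)$ therefore satisfies $\dot y\leq-\kappa y^2+O((\mu+\nu)^2)$. It blows up in neither time direction, so $y=O(\mu+\nu)$. Hence $\|DI\|_\infty=O(\mu+\nu)$.

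It follows that $|I|\geq\mu/2$ on a ball whose radius is comparable to $\mu/(\mu+\nu)$. So $\mu^{d+2}(\mu+\nu)^{-d}=O(\nu^2/N^2)$, which forces $\mu=o(\nu)$.\End

Put $J=NI/\nu$, which is bounded in $L^2$. Differentiating $K(\theta,I)=E+U$ gives
\[
\partial_\omega I=DI\,(\omega-K_I)-K_\theta+\nabla U=O(\nu|I|+\nu^2/N).
\]
So $\partial_\omega J\to0$ in $L^2$. By (a) and \eqref{L2}, $\av{\bar Q(J,J)}\leq C\delta\rho^2/g$ for large $n$.

Use $s=\phi_1$ and $z=\phi_2-\varsigma_n\phi_1$ as coordinates. The set of $\theta$ where $|s|,|z|\leq\rho/4$ has measure $c\rho^2$. It thus contains a point at which \eqref{ric} applies and $\bar Q(J,J)\leq C\delta/g$. Follow the orbit of this point, with $\nu t$ as the new time. By Claim 1, $\dot\theta\to\omega$ uniformly, and on $[-1,1]$
\begin{gather*}
s'=1+Q(k_{n-1}/N,J)+o(|J|),\qquad z'=Q(m_n/N,J)+o(|J|),\\
J'=\frac{N}{\nu^2}\nabla U+o(|J|),\qquad (Y/\nu)'=-(Y/\nu)Q(Y/\nu)+\nu^{-2}D^2U+o(1).
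\end{gather*}
So $s,z,J$ and $Y/\nu$ are bounded and equi-Lipschitz. Pass to a uniformly convergent subsequence, and call the limits $s,z,J,Y$. Put $\partial=e'\partial_s+m\,\partial_z$. By (b), as long as $|s|,|z|\leq2$,
\begin{equation}\label{limit}
s'=1+\bar Q(e',J),\quad z'=\bar Q(m,J),\quad J'=\frac\delta g\,\partial w,\quad Y'=-Y\bar QY+\frac\delta g\,\partial^2w .
\end{equation}

\medskip\noindent\textbf{Claim 2.} $|s'-1|+|z'|\leq C\sqrt\delta$ on $[-1,1]$.

\Proof Put $|\xi|_*=\bar Q(\xi,\xi)^{1/2}$. Then $|e'|_*,|m|_*\leq C\sqrt g$ and $|J(0)|_*\leq C\sqrt{\delta/g}$. Also $|J'|_*\leq C\delta/(\rho\sqrt g)$, and $J'=0$ when $|s|>\rho$. While $s'\geq\frac12$, the time spent in $\{|s|\leq\rho\}$ is at most $4\rho$, so $|J|_*\leq C\sqrt{\delta/g}$. For small $\delta$ the claim follows by continuity.\End

Let $\xi(t)=(1-|t|)\bar Qm$. By \eqref{limit} and completing the square,
\[
\tfrac d{dt}Y(\xi,\xi)\leq\bar Q^{-1}(\xi',\xi')+\tfrac\delta g\,\partial^2w(\xi,\xi).
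\]
Put $\alpha=\bar Q(e',m)$ and $\beta=\bar Q(m,m)$, so that $|\alpha|\leq Cg$ and $c_0g\leq\beta\leq Cg$. Integrating over $[-1,1]$, we obtain
\[
0\leq2\beta+\frac\delta g\int_{-1}^1(1-|t|)^2(\alpha\partial_s+\beta\partial_z)^2w\,dt .
\]
The integrand vanishes unless $|t|\leq C\rho$. By Claim 2 we may replace $z(t)$ by $z(0)$, $dt$ by $ds$ and $1-|t|$ by $1$, at a cost of at most $C\sqrt\delta\,g^2/\rho$. The terms containing $\partial_s$ then integrate to zero, and $f''(z(0)/\rho)=-2$. Hence
\[
0\leq2\beta-\frac{\delta}{g\rho}\Big(2\beta^2\int f-C\sqrt\delta\,g^2\Big).
\]
Since $\rho=\delta^2$, this is false for small $\delta$. Lemma \ref{bump} is proved.\End

\subsection{Proof of Lemma \ref{distort}}

We use the classical normal form of Arnold and Moser \cite{Mo}. In the form stated here, it is the Nash--Moser theorem \cite{Ha} applied to $(\varphi,\lambda)\mapsto\lambda+\varphi_*\omega$; see also \cite{Bo}.
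\begin{quote}
\emph{Let $\omega$ be Diophantine. There is an integer $s_0\geq1$ such that every $C^\infty$ vector field $X$ on $\T^d$ close enough to $\omega$ in $C^{s_0}$ can be written $X=\lambda+\varphi_*\omega$. Here $\lambda\in\R^d$ depends continuously on $X\in C^\infty$, and $\varphi$ is a $C^\infty$ diffeomorphism with $\|\varphi-\id\|_{C^1}\leq C\|X-\omega\|_{C^{s_0}}$.}
\end{quote}
Averaging the identity $X\circ\varphi=\lambda+\partial_\omega\varphi$ gives
\begin{equation}\label{lam}
\lambda=\av{X-\omega}+O(\|X-\omega\|_{C^{s_0}}^2).
\end{equation}

Write $k=k_n$, $N=N_n$, $\nu=\nu_n$, $\hat k=k/N$ and $\varkappa=\bar Q(\hat k,\hat k)$. By \eqref{mink}, $\nu=O(1/N)$. We work with functions of $(\theta,\phi)\in\T^d\times\T$ and of a parameter $c\in\R^d$, $|c|\leq1$, which are evaluated at $\phi=k\cdot\theta$. For such functions, $O(N^{-l})$ refers to all derivatives in $(\theta,\phi,c)$.

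\medskip\noindent\emph{The graph.} Put
\[
\psi(\phi)=\phi+a\sin\phi,\qquad G=a\cos\psi^{-1},\qquad\sigma=G/\varkappa,\qquad G_1=\sigma+\tfrac12\varkappa\sigma^2=(G+\tfrac12G^2)/\varkappa .
\]
Let $R(\theta,\phi)$ be the solution with zero mean in $\theta$ of
\[
\partial_\omega R=\frac{\chi}{\bar\chi}\,G_1-\sigma-\frac12Q(\hat k,\hat k)\sigma^2 .
\]
The right side has zero mean in $\theta$, and it vanishes if $H=H_0$. Consider the closed one-form
\[
I_c=\frac\nu N\big(c+\sigma(k\cdot\theta)\hat k\big)+\frac{\nu^2}{N^2}\nabla\big[R(\theta,k\cdot\theta)\big],
\]
and put $U=K(\theta,I_c)-\frac\nu N\omega\cdot c$. The graph of $I_c$ is invariant for $K-U$. If $c=O(1/N)$, then \eqref{K} gives
\[
U=\frac{\nu^2}{N^2}\Big(\frac{\chi(\theta)}{\bar\chi}\,G_1(\phi)+O(1/N)\Big).
\]
As in Lemma \ref{bump}, $V_n=-U\circ h^{-1}$ then obeys the required bound, with $C_a=C\|G+\frac12G^2\|_{C^{2d+1}}$. The vector field on the graph is
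\[
K_I(\theta,I_c)=\omega+\frac\nu NF(\theta,\phi,c),\qquad F=Q(\theta)\big(c+\sigma(\phi)\hat k\big)+O(1/N).
\]
It remains to choose $c=O(1/N)$ so that this field is conjugate to $\omega$.

\medskip\noindent\emph{An approximate conjugacy.} Let $\Psi(\theta)=\theta+v(\theta,k\cdot\theta)/N$, with $v=v_0(\phi)+\nu v_1(\theta,\phi)$. Then $\partial_\omega\Psi-K_I(\Psi,I_c\circ\Psi)=\frac\nu N\mathcal E$, where
\[
\mathcal E=v_0'+\partial_\omega v_1+\nu\partial_\phi v_1-F(\theta+v/N,\phi+\hat k\cdot v,c).
\]
Up to $O(1/N)$, this is $v_0'+\partial_\omega v_1-Q(\theta)\big(c+\sigma(\phi+\hat k\cdot v_0)\hat k\big)$. The latter expression vanishes for
\begin{equation}\label{lead}
c=0,\qquad v_0=\frac{a\sin\phi}{\varkappa}\,\bar Q\hat k,\qquad\partial_\omega v_1=(\sigma\circ\psi)\,(Q-\bar Q)\hat k .
\end{equation}
Since $\varkappa\,\sigma'\circ\psi=\psi''/\psi'$, its linearization at \eqref{lead} leads to the equation
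\[
w_0'+\partial_\omega w_1-Q(\theta)\Big(\dot c+\frac{\psi''}{\varkappa\psi'}\,(\hat k\cdot w_0)\,\hat k\Big)=f(\theta,\phi)
\]
for $(w_0,w_1,\dot c)$. This can be solved for every smooth $f$. Let $\bar f(\phi)$ be the mean of $f$ in $\theta$. Averaging in $\theta$ and multiplying by $\hat k$, we find for $u=\hat k\cdot w_0$
\[
(u/\psi')'=\big(\hat k\cdot\bar f+\bar Q(\hat k,\dot c)\big)/\psi' .
\]
There is a periodic solution for exactly one value of $\bar Q(\hat k,\dot c)$. With this $u$, the averaged equation determines $w_0'$. The condition $\av{w_0'}=0$ then determines $\bar Q\dot c$, in agreement with the value just found. Finally, $w_1$ solves a cohomological equation. The solution depends linearly and continuously on $f$ in $C^\infty$, uniformly in $n$.

Suppose first that $H=H_0$. Then nothing depends on $\theta$, we have $v_1=0$, and $\mathcal E=0$ is an ordinary differential equation on the circle. Its linearization is onto, with a bounded right inverse. The implicit function theorem gives an exact smooth solution within $O(1/N)$ of \eqref{lead}. In this case put $\varphi=\id$.

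Suppose now that $\omega$ is of constant type. If $\mathcal E=O(N^{-l})$ with $l\geq1$, subtracting the solution of the linearized equation with $f=\mathcal E$ gives $\mathcal E=O(N^{-l-1})$. After finitely many steps we have $v$ and $c_*$, within $O(1/N)$ of \eqref{lead}, with $\mathcal E=O(N^{-2s_0-2})$.

In both cases
\begin{equation}\label{DPsi}
D\Psi=\Id+a\cos(k\cdot\theta)\,\Pi+o(1),
\end{equation}
so $\Psi$ is a diffeomorphism.

\medskip\noindent\emph{The exact conjugacy for constant type.} Let $|c-c_*|\leq\varrho:=N^{-2s_0-1}$, and let $X_c$ be the pull-back of $K_I(\cdot,I_c)$ by $\Psi$. Then
\[
X_c-\omega=\frac\nu N(D\Psi)^{-1}\big[(Q+O(1/N))(c-c_*)-\mathcal E\big],\qquad\|X_c-\omega\|_{C^{s_0}}=O(\nu N^{s_0-1}\varrho).
\]
By \eqref{lam}, \eqref{DPsi} and the Riemann--Lebesgue lemma,
\[
\lambda(X_c)=\frac\nu N\Big[\Big(\Id+\big((1-a^2)^{-1/2}-1\big)\Pi\Big)\bar Q\,(c-c_*)+o(\varrho)\Big].
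\]
The matrix is invertible, so Brouwer's theorem gives $c$ with $\lambda(X_c)=0$. Then $X_c=\varphi_*\omega$, with $\|\varphi-\id\|_{C^1}=o(1/N)$.

In both cases, $h_n=h\circ\Psi\circ\varphi$ and the graph of $I_c$ form the required torus, by \eqref{DPsi}.\End

\subsection{Proof of Theorem \ref{destr}}

By Lemma \ref{res} we may assume that $\omega$ is non-resonant.

For (1), apply Lemma \ref{bump} to $H_0$. This is possible since $B(m,m)\geq\frac14$ by \eqref{dirs}. The potentials are bounded in $C^{2d}$, and
\[
|D^{2d-1}V_n(x)-D^{2d-1}V_n(x')|\leq C\min(|x-x'|,1/N_n).
\]
Since $\sup_t\min(t,1/N_n)/\varpi(t)\to0$, (1) follows.

For (2) and (3), fix $a$ and apply Lemma \ref{distort} $L$ times, starting from $H_0$, with indices $n_1<\dots<n_L$. If $\omega$ is not of constant type we take $L=1$. Below, $o(1)$ denotes errors which are as small as we wish when each index is large in terms of $a$, $L$ and the preceding indices. Put
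\[
\Pi_0\xi=(e\cdot\xi)Be,\qquad\Theta_j(\theta)=\prod_{i\leq j}\big(1+a\cos(k_{n_i}\cdot\theta)\big).
\]
By the Riemann--Lebesgue lemma,
\[
\av{\Theta_j}=1+o(1),\quad\av{\Theta_j^2}=(1+a^2/2)^j+o(1),\quad\av{\Theta_j^{-2}}=(1-a^2)^{-3j/2}+o(1).
\]
We claim that after $j$ steps
\[
A=\Id+(\Theta_j-1)\Pi_0+o(1),\qquad p\circ h=y_0+o(1).
\]
This holds for $j=0$. If it holds for $j$, then
\[
\bar Q=B+(\av{\Theta_j^{-2}}-1)\,Be\otimes Be+o(1).
\]
So $\Pi=\Pi_0+o(1)$, and Lemma \ref{distort} gives the claim for $j+1$.

From this formula for $\bar Q$ we get $\bar Q(e,e)=\av{\Theta_j^{-2}}+o(1)$ and $|\bar Q|\leq C\av{\Theta_j^{-2}}$. By \eqref{dirs}, also $\bar Q(m,m)\geq\frac15\av{\Theta_j^{-2}}$. Hence Lemma \ref{bump} applies, with $c_0$ depending only on $H_0$.

On the set $\{\Theta_j\geq\frac12\}$ we have $\chi\geq c$. By the Cauchy--Schwarz inequality, this set has measure at least $c/\av{\Theta_j^2}$. Since $(1-a^2)^{-1/2}\geq1+a^2/2$, the distortion after $j$ steps satisfies
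\begin{equation}\label{growth}
\mathcal D\geq c\,\frac{\av{\Theta_j^{-2}}}{\av{\Theta_j^2}}\geq c\,(1-a^2)^{-j}.
\end{equation}

After the $L$-th step, apply Lemma \ref{bump} with a large index $n_{L+1}$. We obtain $V=V^1+\dots+V^{L+1}$ such that $H_0+V$ has no $\omega$-graph, and $\|V^i\|_{C^l}\leq\eta_iN_{n_i}^{l-2d}$ for $l\leq2d+1$, where
\[
\eta_i=C\,C_a\big(\nu_{n_i}N_{n_i}^{d-1}\big)^2\quad(i\leq L),\qquad\eta_{L+1}=C(1-a^2)^L .
\]
The bounds for $l=2d\pm1$ give
\[
2^{2dj}\|(S_{2^j}-S_{2^{j-1}})V^i\|_\infty\leq C\eta_i\min(2^j/N_{n_i},N_{n_i}/2^j).
\]
We may assume $N_{n_{i+1}}\geq2N_{n_i}$. Schur's test then yields $\|V\|_{B^{2d}_{\infty,q}}\leq C\|(\eta_i)\|_{\ell^q}$ for $1\leq q\leq\infty$.

If $\omega$ is not of constant type, choose $a$ close to $1$ to make $\eta_2$ small, and then $n_1$ large to make $\eta_1$ small. This proves (3), and also (2) for such $\omega$.

If $\omega$ is of constant type, fix $2<q'<q$ and take $L=\lceil a^{-q'}\rceil$. By \eqref{mink},
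\[
\|V\|_{B^{2d}_{\infty,q}}\leq C\big(aL^{1/q}+\exp(-La^2)\big),
\]
which tends to $0$ as $a\to0$. This proves (2).\End

\section{Persistence of Lagrangian torus at the critical regularity}

We now prove Theorem \ref{pers}. Note that $\tau\geq1$ and $r\geq4$. Fix an integer $M\geq r+1$, and put $N_j=b^j$, where $b$ is a large power of $2$. Constants called $C_0$ do not depend on $b$. Constants called $C$, and those implied by $O(\cdot)$, may depend on $b$. None of them depends on $j$ or $\eps$, and $\eps$ is chosen last. For functions on $\T^d$ put
\[
|f|_j=\sum_{l\leq M}N_j^{-l}\|D^lf\|_{L^{4/3}} .
\]
The standard multiplier estimates give
\begin{equation}\label{trunc}
|(1-S_{N_{j+1}})f|_{j+1}\leq C_0b^{-M}|f|_j .
\end{equation}
Let $f$ be a trigonometric polynomial of degree at most $N$ with zero mean. The solution of $\partial_\omega u=f$, $\av u=0$, satisfies
\begin{equation}\label{small}
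\|D^lu\|_\infty\leq C_lN^{\tau+l}\|f\|_{L^{4/3}} .
\end{equation}
Indeed, the numbers $k\cdot\omega$ with $|k|\leq N$ are $\gamma(2N)^{-\tau}$-separated. Hence the sequence $(1/|k\cdot\omega|)_{0<|k|\leq N}$ has $\ell^{4/3}$ norm at most $C_0N^\tau$. Now apply the inequalities of H\"older, Hausdorff--Young and Bernstein.

\subsection{The iteration}

We construct smooth diffeomorphisms $h_j$, smooth closed one-forms $p_j$ and constants $E_j$, starting from $h_0=\id$, $p_0=y_0$ and $E_0=H_0(y_0)$. At step $j$ we use the Hamiltonian $H_j=H_0+P_j$, where $P_0=0$ and
\[
P_j(x,y)=S_{N_j}P(x,y)+a_j(x)\qquad(j\geq1).
\]
In cases (ii) and (iii) we take $a_j=0$. In case (i) we take
\[
a_j=S_{4N_j}\big[G_j(\cdot,p_j(\cdot))\big],\qquad G_j=P-S_{N_j}P .
\]
This term adapts the smoothing to the graph of $p_j$. In all cases, for $l\leq M$,
\begin{equation}\label{Pj}
|D^l\partial_y^2P_j|+|D^l\partial_y^3P_j|\leq C_0\eps N_j^l,\qquad|D^l\partial_y(P_{j+1}-P_j)|\leq C\eps N_j^{l+1-r}.
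\end{equation}
Moreover, $P_j\to P$ and $\partial_yP_j\to\partial_yP$ uniformly.

Put $A_j=Dh_j$ and $\Lambda_j=|A_j|+|A_j^{-1}|$. With $H_j$ and its derivatives evaluated at $(h_j,p_j\circ h_j)$, define
\[
W_j=H_j-E_j,\qquad Z_j=A_j^{-1}\partial_yH_j-\omega,\qquad Q_j=A_j^{-1}\,\partial_y^2H_j\,A_j^{-T}.
\]
We measure the errors by
\[
w_j=N_j^r|W_j|_j,\qquad z_j=N_j^{\tau+1}|Z_j|_j,\qquad e_j=w_j+z_j .
\]
Thus $e_0=0$. With $S=S_{N_{j+1}}$, define $\sigma_j$ and $v_j$ of zero mean, and $\xi_j\in\R^d$, by
\begin{equation}\label{step}
\begin{gathered}
\partial_\omega\sigma_j=\av{W_j}-SW_j,\qquad\xi_j=-\av{Q_j}^{-1}\av{Z_j+Q_j\nabla\sigma_j},\\
\iota_j=\xi_j+\nabla\sigma_j,\qquad\partial_\omega v_j=S(Z_j+Q_j\iota_j).
\end{gathered}
\end{equation}
Then put $\Phi_j=\id+v_j$ and
\[
h_{j+1}=h_j\circ\Phi_j,\qquad p_{j+1}=p_j+(A_j^{-T}\iota_j)\circ h_j^{-1},\qquad E_{j+1}=E_j+\av{W_j}+\omega\cdot\xi_j .
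\]
The form $p_{j+1}$ is closed, since $p_{j+1}-p_j$ is the push-forward of $\iota_j$ by $h_j$.

Suppose that
\begin{equation}\label{Qj}
|Q_j|_j\leq C_0,\qquad|\av{Q_j}^{-1}|\leq C_0 .
\end{equation}
Then \eqref{small} gives $\|\nabla\sigma_j\|_\infty\leq Cw_jN_j^{-\tau-1}$, and hence
\begin{equation}\label{xi}
|\xi_j|\leq(C_0z_j+Cw_j)N_j^{-\tau-1},\qquad|\partial_\omega v_j|_{j+1}+N_j^{-1}|D\partial_\omega v_j|_{j+1}\leq Ce_jN_j^{-\tau-1}.
\end{equation}
For $l\leq M+2$ it also gives
\begin{equation}\label{inc}
\|D^l\iota_j\|_\infty\leq Ce_jN_j^{l-\tau-1},\qquad\|D^lv_j\|_\infty\leq Ce_jN_j^{l-1}.
\end{equation}

\subsection{The distortion of the conjugacy}

The matrices $A_j$ need not stay bounded. The next lemma shows that all their moments do.

\begin{Lemma}\label{geom}
Assume that \eqref{inc} holds for $j<J$ and that $\sum_{j<J}e_j^2\leq\eps$. If $b$ is large and $\eps$ is small, the following hold for $j\leq J$.
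\begin{enumerate}
\item[(1)] $|D^l(A_j^{\pm1})|\leq C_0N_j^l|A_j^{\pm1}|$ for $l\leq M+1$, and $\|\Lambda_j\|_\infty\leq C_0\exp(C\sqrt j)$.
\item[(2)] $\|\Lambda_j\|_{L^q}\leq C_0\exp(C_q\eps)$ for every $q\geq2$, and $\|A_j-\Id\|_{L^2}\leq C\sqrt\eps$.
\item[(3)] $\|p_j-y_0\|_{C^{3/2}}\leq C\sqrt\eps$, $|p_J-p_j|\leq N_j^{-3/2}$, and $|D^lp_j|\leq N_j^{l-1}$ for $1\leq l\leq M+1$.
\item[(4)] $|f\circ h_j|_j\leq C_0\sum_{l\leq M}N_j^{-l}\|D^lf\|_{L^2}$ for every smooth $f$, and \eqref{Qj} holds.
\end{enumerate}
\end{Lemma}

\Proof (1) Let $\Gamma_j=A_j^{-1}D^2h_j$ and $\eta_j=\max_{l\leq M}N_j^{-l-1}\|D^l\Gamma_j\|_\infty$. We have
\[
\Gamma_{j+1}=(D\Phi_j)^{-1}\big[(\Gamma_j\circ\Phi_j)(D\Phi_j,D\Phi_j)+D^2v_j\big].
\]
So $\eta_{j+1}\leq C_0b^{-1}\eta_j+Ce_j$, and $\sum\eta_j^2\leq C\eps$ for large $b$. The first bound follows from $DA_j=A_j\Gamma_j$ and $D(A_j^{-1})=-\Gamma_jA_j^{-1}$. The second follows from $\sum_{i<j}e_i\leq\sqrt j$.

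(2) Let $F(A)$ be $|A|^q$ or $|A^{-1}|^q$. For small $X$, the first two derivatives of $X\mapsto F(A(\Id+X))$ are bounded by $C_qF(A)$, uniformly in $A$. Let $\mathcal L(A)$ be the first derivative at $X=0$. From $DA_j=A_j\Gamma_j$ we get
\[
|\nabla\mathcal L(A_j)|\leq C_q\eta_jN_jF(A_j),\qquad A_{j+1}=A_j\big(\Id+Dv_j+O(\eta_je_j)\big).
\]
Therefore
\[
F(A_{j+1})\leq F(A_j)+\mathcal L(A_j)Dv_j+C_q(e_j^2+\eta_je_j)F(A_j).
\]
Integrate the linear term by parts, and use $|v_j|\leq Ce_j/N_j$. Its mean is at most $C_q\eta_je_j\av{F(A_j)}$. Thus
\[
\av{F(A_{j+1})}\leq\big(1+C_q(e_j^2+\eta_j^2)\big)\av{F(A_j)},
\]
and $\av{F(A_j)}\leq F(\Id)\exp(C_q\eps)$. Since $\av{A_j}=\Id$, we also get $\av{|A_j-\Id|^2}=\av{|A_j|^2}-d\leq C\eps$.

(3) The gradient in $x=h_j(\theta)$ is $A_j^{-T}\nabla_\theta$. By (1) and \eqref{inc}, for $l\leq M+1$,
\begin{equation}\label{dp}
\|D^l(p_{j+1}-p_j)\|_\infty\leq C\sqrt\eps\,\exp(C\sqrt j)\,N_j^{l-\tau-1}\leq C\sqrt\eps\,N_j^{l-7/4}.
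\end{equation}
Interpolating and summing gives (3).

(4) By (1) and the chain rule,
\[
|D^l(f\circ h_j)|\leq C_0\Lambda_j^lN_j^l\sum_{i\leq l}N_j^{-i}|D^if|\circ h_j .
\]
By H\"older's inequality, a change of variables and the bound $(\det A_j)^{-1}\leq\Lambda_j^d$,
\[
\|\Lambda_j^M\,f\circ h_j\|_{L^{4/3}}\leq\|\Lambda_j^{M+d/2}\|_{L^4}\|f\|_{L^2}.
\]
With (2), this gives the first assertion. Next, (1), (3) and \eqref{Pj} give
\[
|D^lQ_j|\leq C_0\Lambda_j^{l+2}N_j^l,\qquad|Q_j-B|\leq C\Lambda_j^2\big(|A_j-\Id|+\sqrt\eps\big).
\]
By (2), $|Q_j|_j\leq C_0$ and $|\av{Q_j}-B|\leq C\sqrt\eps$.\End

\subsection{A square function along the graph}

The passage from $H_j$ to $H_{j+1}$ is measured by
\[
\Delta_j(x)=(P_{j+1}-P_j)(x,p_{j+1}(x)),\qquad\beta_j=N_j^r\sum_{l\leq M}N_j^{-l}\|D^l\Delta_j\|_{L^2}.
\]

\begin{Lemma}\label{square}
If $p_0,\dots,p_J$ satisfy Lemma \ref{geom}(3), then $\sum_{j<J}\beta_j^2\leq C\eps^2$.
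\end{Lemma}

\Proof In case (ii), use Bernstein's inequality and the chain rule. In case (iii), use Plancherel's theorem. Consider case (i). We have $|G_j|\leq C\eps N_j^{-r}$ and $|\partial_yG_j|\leq C\eps N_j^{1-r}$, and
\begin{equation}\label{crude}
\|D^l\Delta_j\|_\infty\leq C\eps N_j^{l-r}\qquad(l\leq M+1).
\end{equation}
In particular $\beta_0\leq C\eps$, so let $j\geq1$.

Let $p$ be one of the $p_i$, and let $\mathcal K$ be the kernel of $S_4$ on $\R^d$. For a function $f(x,y)$ put
\[
\mathcal T_Nf(x)=\int\mathcal K(u)\Big[f(x,p(x))-f\Big(x+\frac uN,\;p(x)+Dp(x)\frac uN\Big)\Big]du .
\]
Since $|p(x+u)-p(x)-Dp(x)u|\leq C|u|^{3/2}$,
\begin{equation}\label{tangent}
(1-S_{4N})[f(\cdot,p)]=\mathcal T_Nf+O(\|\partial_yf\|_\infty N^{-3/2}).
\end{equation}
If the spectrum of $f$ lies in the ball of radius $N$, then $\mathcal T_Nf=0$. Indeed $|Dp|\leq1$, so the restriction of $f$ to a tangent plane of the graph has spectrum in the ball of radius $2N$.

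\medskip\noindent\emph{Reduction to the $L^2$ norm.} Apply \eqref{tangent} with $p=p_{j+1}$, $N=2N_{j+1}$ and $f=(S_{N_{j+1}}-S_{N_j})P$. Since $S_{8N_{j+1}}$ fixes $a_j$ and $a_{j+1}$, we get
\[
(1-S_{8N_{j+1}})\Delta_j=O(\eps N_j^{-r-1/2}).
\]
Interpolate this with \eqref{crude}, and use Bernstein's inequality for $S_{8N_{j+1}}\Delta_j$. This gives
\begin{equation}\label{beta}
\beta_j\leq CN_j^r\|\Delta_j\|_{L^2}+C\eps N_j^{-1/(2M+2)}.
\end{equation}

\medskip\noindent\emph{The $L^2$ norm.} From now on $p=p_J$. We have $\Delta_j=(G_j-G_{j+1})(\cdot,p_{j+1})+a_{j+1}-a_j$. Replacing $p_j$ and $p_{j+1}$ by $p$ costs $O(\eps N_j^{-r-1/2})$. So
\[
\Delta_j=(1-S_{4N_j})[G_j(\cdot,p)]-(1-S_{4N_{j+1}})[G_{j+1}(\cdot,p)]+O(\eps N_j^{-r-1/2}).
\]
By \eqref{tangent} and the identity $\mathcal T_{N_j}G_j=\mathcal T_{N_j}P$,
\begin{equation}\label{Delta}
\Delta_j=\mathcal T_{N_j}P-\mathcal T_{N_{j+1}}P+O(\eps N_j^{-r-1/2}).
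\end{equation}

Let $F(x)=(D^{r-1}P)(x,p(x))$. This function does not depend on $j$, and its Lipschitz constant is at most $C\eps$. Expand $P$ along the tangent plane by Taylor's formula. The moments of $\mathcal K$ of positive order vanish, so only the integral remainder of order $r-1$ survives. In it we replace the point of the tangent plane by the point of the graph above the same base point. As $D^{r-1}P$ is Lipschitz, this gives
\begin{multline*}
\mathcal T_NP(x)=-N^{1-r}\int\!\!\int_0^1\mathcal K(u)\frac{(1-t)^{r-2}}{(r-2)!}\,F\Big(x+\frac{tu}N\Big)\big[(u,Dp(x)u)^{\otimes(r-1)}\big]\,dt\,du\\+O(\eps N^{-r-1/2}).
\end{multline*}
The main term is a finite sum. Each summand is $N^{1-r}$, times a bounded function of $x$, times a Fourier multiplier $\mu_\alpha(\xi/N)$ applied to a component of $F$. Here $|\alpha|=r-1$ and
\[
\mu_\alpha(\xi)=\int_0^1(1-t)^{r-2}\int\mathcal K(u)\,u^\alpha\exp(it\,u\cdot\xi)\,du\,dt .
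\]
This symbol is bounded, and it vanishes for $|\xi|\leq1$. Hence
\[
\sum_jN_j^{2r}\|\mathcal T_{N_j}P\|_{L^2}^2\leq C\eps^2+C\sum_{k\in\Z^d}|\hat F(k)|^2\sum_{N_j<|k|}N_j^2\leq C\eps^2+C\|DF\|_{L^2}^2\leq C\eps^2 .
\]
Together with \eqref{beta} and \eqref{Delta}, this proves the lemma.\End

\subsection{Proof of Theorem \ref{pers}}

We show by induction on $J$ that the iteration is defined up to step $J$, that \eqref{inc} holds for $j<J$, and that $\sum_{j\leq J}e_j^2\leq\eps$. This is clear for $J=0$. Assume it for $J$. Lemma \ref{geom} gives \eqref{Qj} for $j=J$. So the next step is defined and satisfies \eqref{inc}. Lemmas \ref{geom} and \ref{square} then apply with $J+1$ in place of $J$.

Let $j\leq J$, and drop the index $j$ where no confusion can arise. At the point $(h,\,p\circ h+A^{-T}\iota)$, Taylor's formula gives
\[
H_j=E+W+(\omega+Z)\cdot\iota+R,\qquad A^{-1}\partial_yH_j=\omega+Z+Q\iota+R' .
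\]
The remainders are quadratic in $A^{-T}\iota$. Their coefficients are averages of $\partial_y^2H_j$ and $A^{-1}\partial_y^3H_j$ on the graphs of $(1-t)p_j+tp_{j+1}$, $0\leq t\leq1$. By \eqref{Pj}, \eqref{inc} and Lemma \ref{geom},
\[
|D^lR|+|D^lR'|\leq C\Lambda_j^{l+3}e_j^2N_j^{l-r}\qquad(l\leq M).
\]
Hence $|R|_j+|R'|_j+|Z\cdot\iota|_j\leq Ce_j^2N_j^{-r}$. From \eqref{step} we obtain
\begin{align*}
W_{j+1}={}&\big[(1-S)W+Z\cdot\iota+R\big]\circ\Phi+\Delta_j\circ h_{j+1},\\
Z_{j+1}={}&(D\Phi)^{-1}\Big\{\big[(1-S)(Z+Q\iota)+R'\big]\circ\Phi+(\partial_\omega v)\circ\Phi-\partial_\omega v\Big\}\\
&+A_{j+1}^{-1}\,\partial_y(P_{j+1}-P_j)(h_{j+1},p_{j+1}\circ h_{j+1}).
\end{align*}
For small $\eps$, composition with $\id+tv$ ($0\leq t\leq1$) and multiplication by $(D\Phi)^{-1}$ have norm at most $C_0$ for $|\cdot|_{j+1}$. By \eqref{xi}, \eqref{inc} and \eqref{Qj},
\[
|(\partial_\omega v)\circ\Phi-\partial_\omega v|_{j+1}\leq Ce_j^2N_j^{-\tau-1},\qquad|Z+Q\iota|_j\leq(C_0z_j+Cw_j)N_j^{-\tau-1}.
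\]
Using \eqref{trunc}, \eqref{Pj} and Lemma \ref{geom}, we conclude that
\begin{equation}\label{rec}
\begin{aligned}
w_{j+1}&\leq C_0b^{r-M}w_j+Ce_j^2+C\beta_j,\\
z_{j+1}&\leq C_0b^{\tau+1-M}z_j+Cw_j+Ce_j^2+C\eps N_j^{-\tau}.
\end{aligned}
\end{equation}
Fix $b$ so large that $C_0b^{r-M}\leq\frac12$ and Lemma \ref{geom} holds. Take $\ell^2$ norms over $j\leq J$, first in the inequality for $w$ and then in that for $z$. The sequence $(e_j^2)$ has $\ell^2$ norm at most $\eps$, by the inductive hypothesis. The sequence $(\beta_j)$ has $\ell^2$ norm at most $C\eps$, by Lemma \ref{square}. Hence $\sum_{j\leq J+1}e_j^2\leq C\eps^2\leq\eps$ for small $\eps$, which completes the induction.

By \eqref{dp}, $p_j$ converges to a closed one-form $p$ in $C^s$ for every $s<\tau+1$. By \eqref{inc} and Lemma \ref{geom}(1),
\[
\|h_{j+1}-h_j\|_\infty+\|h_{j+1}^{-1}-h_j^{-1}\|_\infty\leq C\exp(C\sqrt j)\,N_j^{-1}.
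\]
So $h_j$ converges uniformly to a homeomorphism $h$. By Lemma \ref{geom}(2), $h$ and $h^{-1}$ belong to $W^{1,q}$ for every $q<\infty$.

Put $H=H_0+P$. Since $W_j\to0$ in $L^1$, the function $H(x,p(x))$ is constant. Since $A_jZ_j\to0$ in $L^1$, we have $\partial_\omega h=\partial_yH(h,p\circ h)$ in the sense of distributions. Both $h$ and the right side are continuous, so this holds along every line $\theta+t\omega$. As $p$ is closed and of class $C^1$, its graph is invariant, and $t\mapsto(h,p\circ h)(\theta+t\omega)$ is an orbit.

Finally, suppose that $P\in C^{r'}$ with $r<r'<r+1$. Then $\beta_j\leq C\|P\|_{C^{r'}}N_j^{r-r'}$, and \eqref{rec} gives $\sum e_j<\infty$. Hence $\Lambda_j$ is uniformly bounded, and $|A_{j+1}-A_j|\leq Ce_j\Lambda_j$ is summable. So $h$ is a $C^1$ diffeomorphism. This completes the proof of Theorem \ref{pers}, and with it the proof of Theorem \ref{main}.\End

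\end{document}
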